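\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ddc}{\mathrm{dd}^{\mathrm{c}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}

\title{A second main theorem for transcendental classes\\
on compact K\"ahler manifolds}
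\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a second main theorem for entire curves in an arbitrary compact
K\"ahler manifold, with growth measured by any big $(1,1)$-class. This extends
the Ru--Vojta inequality from line bundles to transcendental classes. The
exceptional analytic subset and the truncation level do not depend on the
curve, and the same data give an $abc$ type inequality for compact curves. The
resulting defect relation is attained on manifolds with no nonconstant
meromorphic function.

The proof uses neither linear systems nor Wronskians. Its main ingredient is a
Siegel lemma for closed positive currents on high powers of the manifold,
obtained from test curves and the law of large numbers.
\end{abstract}

\tableofcontents

\section{Introduction and results}

Cartan's second main theorem \cite{Car33} limits how closely an entire curve in
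$\PP^n$ can approach a family of hyperplanes. Through \cite{EF08,Ru09,Aut11},
among other works, it grew into the general theorem of Ru and Vojta
\cite{RV20}, which treats divisors on a projective variety with a big line
bundle. There are now versions for closed subschemes \cite{RW21,Voj23} and with
truncated counting functions \cite{RTW21}. For recent work on divisors in
subgeneral position and on surfaces, see \cite{NC26,SMT26}.

The Ru--Vojta inequality and its variants are proved by applying Cartan's
theorem to a filtered space of sections. Yet both sides of the inequality make
sense for every big class on a compact K\"ahler manifold, and this raises the
problem of whether it holds in that generality. Sections are of no help here.
The manifold may have no nonconstant meromorphic function, and even on a
projective manifold a big class need not lie in the span of the line bundles.
The second main theorems known to us that allow non-projective targets assume
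that the map has maximal rank \cite{Don26}, that the target is negatively
curved \cite{RS17}, or that it is a (semi-)torus \cite{NW14}.

In this paper we solve the problem for all compact K\"ahler manifolds and all
big classes.

\paragraph{The second main theorem.}
Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension
$n\geq1$, and let $\alpha=\{\theta\}$ be a big class. We put
$\ddc=\frac{i}{\pi}\partial\bar\partial$.

Let $Y\neq X$ be a nonempty closed analytic subspace. A \emph{Weil function} of
$Y$ is a function $\lambda_Y\geq0$ that is locally $-\log\max_k|g_k|+O(1)$,
where the $g_k$ generate the ideal of $Y$. Choose a K\"ahler modification
$\pi:X'\to X$ on which $Y$ pulls back to a divisor $E$, and set
\[
\beta(\alpha,Y):=\frac1{\vol(\alpha)}\int_0^\infty
\vol(\pi^*\alpha-\tau\{E\})\,\mathrm d\tau\ \in(0,\infty).
\]
For a line bundle this is the constant of \cite{RV20}. For a prime divisor and
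a transcendental class it is the expected Lelong number of \cite{DZ24}.

Fix such subspaces $Y_1,\dots,Y_q$, and write $\lambda_j=\lambda_{Y_j}$ and
$\beta_j=\beta(\alpha,Y_j)$. A family of subspaces \emph{intersects properly}
if, at each point lying on at least two of them, the ideals of those through
the point are generated by disjoint subsets of a single regular sequence.
Examples are a single subspace, pairwise disjoint subspaces, and divisors in
general position. Throughout, $I$ runs over the subsets of $\{1,\dots,q\}$ for
which $(Y_j)_{j\in I}$ intersects properly. For a holomorphic map $f$ from a
connected Riemann surface to $X$, with image not contained in $\bigcup_jY_j$,
we define
\[
\Lambda(x):=\max_I\sum_{j\in I}\beta_j\lambda_j(x),\qquad
k_f(z):=\max_I\sum_{j\in I}\beta_j\ord_zf^*Y_j .
\]
When the source is $\CC$ and $r\geq1$, we write $\cM_r(u)$ for the mean of $u$
on $\{|z|=r\}$, and
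\[
T_\theta(r):=\int_1^r\frac{\mathrm dt}t\int_{|z|<t}f^*\theta,\qquad
N(r,k):=\int_1^r\frac{\mathrm dt}t\sum_{|z|<t}k(z).
\]
The function $T_\theta$ depends only on $\alpha$, up to $O(1)$.

\begin{theorem}[=Theorem \ref{thm:main}]\label{ithm:main}
For every $\varepsilon>0$ there are an analytic subset $Z\subsetneq X$
containing $\bigcup_jY_j$ and a number $M\geq0$ with the following properties.

\noindent (i) If $f:\CC\to X$ is nonconstant and $f(\CC)\not\subset Z$, then
\begin{equation}\label{eq:smt}
\cM_r(\Lambda\circ f)+N\big(r,(k_f-M)^+\big)\leq(1+\varepsilon)\,T_\theta(r)
\end{equation}
for all $r$ outside a set of finite Lebesgue measure.

\noindent (ii) If $\Sigma$ is a compact connected Riemann surface of genus $g$
and $f:\Sigma\to X$ satisfies $f(\Sigma)\not\subset Z$, then
\begin{equation}\label{eq:abc}
\sum_{z\in\Sigma}(k_f(z)-M)^+\leq(1+\varepsilon)\int_\Sigma f^*\theta
+M\max(2g-2,0).
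\end{equation}
\end{theorem}

For hyperplanes in $\PP^n$ one has $\beta_j=1/(n+1)$, so we recover Cartan's
constant. In that case, the existence of an exceptional set independent of $f$
is due to Vojta \cite{Voj97}. The new content of Theorem \ref{ithm:main}
concerns non-projective $X$, and transcendental $\alpha$ on projective $X$. Our
$Z$ and $M$ are not effective, and we make no claim about the stronger
inequality conjectured by Griffiths and Vojta in terms of $K_X$.

\paragraph{Defect relations.}
We call $f:\CC\to X$ \emph{Zariski dense} if its image lies in no proper
analytic subset. The defect of $Y$ is then
$\delta_f(Y):=\liminf_{r\to\infty}\cM_r(\lambda_Y\circ f)/T_\theta(r)$.

\begin{corollary}[=Corollary \ref{cor:defect}]
Let $f:\CC\to X$ be Zariski dense. If $Y_1,\dots,Y_q$ intersect properly, then
$\sum_j\beta_j\delta_f(Y_j)\leq1$. Moreover,
\[
\sum_{p\in X}\delta_f(p)\leq\frac{n+1}{n}\,\vol(\alpha)^{-1/n}.
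\]
If $X$ has connected finite \'etale covers of unbounded degree, then no point
is deficient.
\end{corollary}

On $\PP^1$ the displayed bound is Nevanlinna's constant $2$. The statements
about points are K\"ahler counterparts of the arithmetic theorems of McKinnon
and Roth \cite{MR15}. In Example \ref{ex:sharp}, the first inequality is an
equality on a manifold of algebraic dimension zero.

\paragraph{A Siegel lemma for currents.}
In place of Cartan's theorem we use an auxiliary potential on a power of $X$.
For a form $\vartheta$ on $X$ let
$\vartheta^{\boxplus m}:=\sum_i\mathrm{pr}_i^*\vartheta$ on $X^m$, and put
\[
\Lambda_m(x_1,\dots,x_m):=\max_I\sum_{j\in I}\beta_j\min_{1\leq i\leq m}
\lambda_j(x_i).
\]

\begin{theorem}[=Theorem \ref{thm:siegel}]
For $0<\eta<1$ and all large $m$, there is a $(\theta+\eta\omega)^{\boxplus m}$-psh
function $\Phi\not\equiv-\infty$ on $X^m$, with analytic singularities, such
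that $\Phi\leq-(1-\eta)m\Lambda_m+O(1)$.
\end{theorem}

Passing to a high power and applying the law of large numbers is the method of
Roth and of Faltings--W\"ustholz \cite{FW94}. We carry it out with test curves
instead of filtrations, and with non-pluripolar masses instead of dimensions.
This dictionary is due to Ross and Witt Nystr\"om \cite{RWN14}; for big classes
see \cite{DZ24,DXZ23}.

We then evaluate $\Phi$ at $(f(z_1),\dots,f(z_m))$, with the $z_i$ very close
to one another, and apply Jensen's formula to the leading term along the
diagonal. A product of Zariski dense sets is Zariski dense, so for such curves
no analogue of Roth's lemma is needed. The remaining curves are reached by
specializing $\Phi$ to the fibres of finitely many families of subvarieties.

Auxiliary polynomials were brought into value distribution by Osgood
\cite{Osg85}. A different potential-theoretic method, giving the constant $2n$
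for hypersurfaces in $\PP^n$, is due to Eremenko and Sodin \cite{ES92}.

\section{Preliminaries}

\subsection{Masses and contact sets}

In this subsection $X$ is any connected compact K\"ahler manifold of dimension
$n$, and $\{\theta\}$ is big. By convention, $\theta$-psh functions are not
identically $-\infty$.

We write $\theta_u^n$ for the non-pluripolar Monge--Amp\`ere measure of a
$\theta$-psh function $u$, and $V_\theta$ for the largest nonpositive
$\theta$-psh function. The mass of $\theta_u^n$ is at most $\vol(\{\theta\})$,
with equality when $u-V_\theta$ is bounded \cite{BEGZ10}. Classes that are not
big have volume zero and contain no positive current of positive mass
\cite{Bou02}.

Let $P(u,v)$ be the largest $\theta$-psh function below $\min(u,v)$, when there
is one. Let $P[u]$ be the usc regularized supremum of the $\theta$-psh
functions $v\leq0$ with $v\leq u+O(1)$. We use three published facts:
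\begin{gather}
\one_{\{u=0\}}\theta_u^n=\one_{\{u=0\}}\theta^n\quad\text{if }u\leq0,
\label{eq:contact}\\
\theta_{P[u]}^n=\one_{\{P[u]=0\}}\theta^n
\quad\text{and}\quad\int_X\theta_{P[u]}^n=\int_X\theta_u^n,\label{eq:model}\\
\theta_{P(u,v)}^n\leq\one_{\{P(u,v)=u\}}\theta_u^n+\one_{\{P(u,v)=v\}}\theta_v^n.
\label{eq:roof}
\end{gather}
The first is the main theorem of \cite{DT21}. The second follows from it and
\cite[Remark 2.5, Theorem 3.8]{DDNL18}. The third is \cite[Lemma 3.7]{DDNL18}.
In particular, $\one_{\{V_\theta=0\}}\theta^n$ is a positive measure of mass
$\vol(\{\theta\})$.

The next lemma, a variant of \cite[Lemma 5.1]{DDNL21}, replaces the fact that
linear subspaces of small codimension have a common nonzero vector.

\begin{lemma}\label{lem:minorant}
Let $V=\vol(\{\theta\})$, and let $u_1,\dots,u_q\leq0$ be $\theta$-psh with
$\sum_j\big(V-\int_{\{u_j=0\}}\theta^n\big)<V$. Then some $\theta$-psh function
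lies below all the $u_j$.
\end{lemma}

\begin{proof}
For $C>0$ put $u_j^C=\max(u_j,V_\theta-C)$, and let $P_C$ be the largest
$\theta$-psh function below all the $u_j^C$. All of these functions have mass
$V$. If $P_C<0$ everywhere, then iterating \eqref{eq:roof} and using
\eqref{eq:contact} gives
\[
V\leq\sum_j\int_{\{u_j^C<0\}}\theta^n_{u_j^C}
\leq\sum_j\Big(V-\int_{\{u_j=0\}}\theta^n\Big)<V.
\]
Hence $\sup_XP_C=0$ for every $C$. As $C\to\infty$, the $P_C$ therefore
decrease to a $\theta$-psh function, which lies below every $u_j$.
\end{proof}

The following bound is familiar for line bundles \cite{MR15} and for K\"ahler
classes \cite{Zha22}. We need it only for the statements about points.

\begin{lemma}\label{lem:point}
For every $p\in X$ we have
$\beta(\{\theta\},p)\geq\frac n{n+1}\vol(\{\theta\})^{1/n}$.
\end{lemma}

\begin{proof}
Let $V=\vol(\{\theta\})$, and let $\pi$ be the blow-up of $p$, with divisor
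$E$. It suffices to prove $\vol(\pi^*\{\theta\}-\tau\{E\})\geq V-\tau^n$ for
$0<\tau^n<V$.

Take coordinates $z$ centred at $p$ in which $\theta\leq C\ddc|z|^2$, and
$\rho>0$ so small that $(\tau+2C\rho^2)^n<V$. Let $\chi$ be smooth, concave and
nondecreasing, with $\chi'=1$ on $(-\infty,-1]$ and $\chi=0$ on $[0,\infty)$.
Put $L_\delta=\frac12\log\frac{|z|^2+\delta^2}{\rho^2}$ and
$F_\delta=\tau\chi(L_\delta)$, extended by zero outside $B=\{|z|<\rho\}$.

Let $P_\delta$ be the largest $\theta$-psh function below $F_\delta$. By
\eqref{eq:model} for the form $\theta+\ddc F_\delta$, its Monge--Amp\`ere
measure is $\one_{\{P_\delta=F_\delta\}}(\theta+\ddc F_\delta)^n$, of mass $V$.
On the part of the contact set inside $B$ we have
$0\leq\theta+\ddc F_\delta\leq\ddc(C|z|^2+\tau L_\delta)$. So the mass inside
$B$ is at most $(\tau+2C\rho^2)^n$, and
\[
\int_{\{P_\delta=0\}\setminus B}\theta^n\geq V-(\tau+2C\rho^2)^n>0.
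\]
These sets decrease as $\delta\searrow0$. Thus $P_\delta$ decreases to a
$\theta$-psh function $\psi$ with Lelong number at least $\tau$ at $p$. By
\eqref{eq:contact}, its mass is at least $V-(\tau+2C\rho^2)^n$. The positive
current $\pi^*\theta_\psi-\tau[E]$ has the same mass. Now let $\rho\to0$.
\end{proof}

\subsection{Analytic singularities}

A quasi-psh function $u$ has \emph{analytic singularities of type} $(c,\fb)$,
with $c>0$ and $\fb$ a nonzero coherent ideal, if locally
$u=c\log\max_k|g_k|+O(1)$ for generators $g_k$ of $\fb$. Its Lelong numbers are
then $\nu(u,x)=c\ord_x\fb$. We always choose Weil functions so that
$-\lambda_Y$ is quasi-psh, which is possible by \cite[Lemma 2.1]{DP04}.

We use Demailly's regularization theorem (\cite[Proposition 3.7]{Dem92} and its
proof; see also \cite[Theorem 3.2]{DP04}). For a $\theta$-psh function $u$,
there are $(\theta+\varepsilon_k\omega)$-psh functions $u_k$, with
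$\varepsilon_k\to0$, having analytic singularities of type
$(1/k,\mathcal I(ku))$. Here $\mathcal I(ku)$ consists of the germs $g$ with
$|g|^2e^{-2ku}$ locally integrable.

\begin{lemma}\label{lem:reg}
If $u\leq-c\lambda_Y+O(1)$ and $k>n/c$, then
$u_k\leq-(c-n/k)\lambda_Y+O(1)$.
\end{lemma}

\begin{proof}
Work in a chart, and let $g$ be a local generator of $\mathcal I(ku)$. For
$x\notin Y$ put $\rho=\rho_0e^{-\lambda_Y(x)}$, with $\rho_0$ small and fixed.
The generators of the ideal of $Y$ are Lipschitz, so $e^{-\lambda_Y}\leq C\rho$
on $B(x,\rho)$. The mean value inequality gives
\[
|g(x)|^2\leq C\rho^{-2n}\sup_{B(x,\rho)}e^{2ku}\int_{B(x,\rho)}|g|^2e^{-2ku}
\leq C'\rho^{2kc-2n}.\qedhere
\]
\end{proof}

The next lemma plays the role of Autissier's concavity lemma \cite{Aut11}.

\begin{lemma}\label{lem:product}
Let $W_1,\dots,W_l$ be subspaces of $X$ that intersect properly. If $u$ is
quasi-psh and $u\leq-c_j\lambda_{W_j}+O(1)$ for each $j$, with $c_j>0$, then
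$u\leq-\sum_jc_j\lambda_{W_j}+O(1)$.
\end{lemma}

\begin{proof}
We argue near a point $x$. We may assume that $u$ is psh, that $l\geq2$, and
that every $W_j$ contains $x$. Complete the regular sequence to a system of
parameters $g=(g_1,\dots,g_n)$, so that $W_j$ is defined by a block $J_j$ of
the $g_k$, the blocks being disjoint. After rescaling, $g$ is a finite proper
map from a small neighbourhood $U$ of $x$ onto the polydisc of radius $2$.

For $s\in(-\infty,0]^n$ let
$H(s)=\sup\{u(y):y\in U,\ |g_k(y)|\leq e^{s_k}\text{ for all }k\}$. This is the
supremum over a polydisc of the psh function $w\mapsto\max_{g^{-1}(w)}u$, so
$H$ is convex and nondecreasing in each variable. Hence
$H_\infty(s):=\lim_{t\to\infty}H(ts)/t$ is subadditive and nonpositive, and
$H(s)\leq H(0)+H_\infty(s)$.

Let $s^{(j)}$ be obtained from $s$ by replacing the coordinates outside $J_j$
with $0$. The hypothesis gives $H_\infty(s^{(j)})\leq c_j\max_{k\in J_j}s_k$.
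By subadditivity, $H(s)\leq H(0)+\sum_jc_j\max_{k\in J_j}s_k$, which is the
claim.
\end{proof}

A potential may be identically $-\infty$ on a submanifold. If the normal bundle
is trivial, we can take its leading term there without any loss of positivity.

\begin{lemma}\label{lem:lead}
Let $\tau:N\to\CC^l$ be a holomorphic submersion with $F=\tau^{-1}(0)$
connected. Let $\Theta$ be a smooth closed real $(1,1)$-form on $N$, and let
$u$ be $\Theta$-psh with analytic singularities of type $(c,\fb)$. Put
$\mu=\min_{y\in F}\ord_y\fb$ and
\[
u_F(y):=\limsup_{y'\to y,\ y'\notin F}\big(u(y')-c\mu\log|\tau(y')|\big),
\qquad y\in F.
\]
Then $u_F$ is $\Theta|_F$-psh with analytic singularities of type
$(c,\fc|_F)$, where $\fc$ is generated by the partial derivatives of order at
most $\mu$ of the sections of $\fb$. Moreover,
$\nu(u_F,y)\geq\nu(u,y)-c\mu$.
\end{lemma}

For $l=0$ we simply put $u_F=u$.

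\begin{proof}
Use local coordinates $(y,\tau)$. After adding a potential of $\Theta$, we may
assume that $u$ is psh. The generators of $\fb$ have expansions
$g_k=\sum_{|\gamma|\geq\mu}g_{k,\gamma}(y)\tau^\gamma$. Therefore
\[
U_s(y):=\max_{|\tau|=s}u(y,\tau)-c\mu\log s
\]
is psh in $y$, convex in $\log s$, and bounded above as $s\to0$. It follows
that $U_s$ decreases as $s\searrow0$. Each $U_s$ is usc, so the limit is $u_F$.
From the expansions,
$u_F=c\log\max_{k,\,|\gamma|=\mu}|g_{k,\gamma}|+O(1)$.

The $g_{k,\gamma}$ with $|\gamma|=\mu$ generate $\fc|_F$. They do not all
vanish identically, by the choice of $\mu$, and their order at $y$ is at least
$\ord_y\fb-\mu$.
\end{proof}

\subsection{Estimates in the plane}

For a measure $\sigma$ on $\CC$, put
$N(r,\sigma)=\int_1^r\sigma(\{|z|<t\})\,\mathrm dt/t$. Jensen's formula states
that, for a difference $u$ of subharmonic functions,
\begin{equation}\label{eq:jensen}
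\cM_r(u)-\cM_1(u)=N(r,\ddc u).
\end{equation}
We also need that means change little under small shifts. Estimates of this
kind underlie difference Nevanlinna theory \cite{HK06}.

\begin{lemma}\label{lem:shift}
Let $0<\delta\leq1$ and $\rho=r(1+\delta/2)$. On $\{|z|<\rho\}$, let $u$ be the
sum of the Poisson integral of a function $\varphi$ and the Green potential of
a signed measure $\sigma$. Put
$A=\cM_\rho(|\varphi|)+|\sigma|(\{|z|<\rho\})$. If $|a|\leq sr$ with
$s\leq\delta/4$, then
\[
\cM_r\big(|u(\cdot+a)-u|\big)\leq CA\,\delta^{-2}s^{1/2},
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
The Green function is $\log|z-w|+\log\rho-\log|\rho^2-\bar wz|$. Hence
$u=H+\int\log|\cdot-w|\,\mathrm d\sigma(w)$ with $H$ harmonic. Differentiating
the kernels gives $|\nabla H|\leq CA/(r\delta^2)$ on
$\{|z|\leq r(1+\delta/4)\}$, so $H$ contributes at most $CAs/\delta^2$.

Since $\log(1+x)\leq\sqrt x$, we have
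\[
\big|\log|z+a-w|-\log|z-w|\big|\leq
|a|^{1/2}\big(|z-w|^{-1/2}+|z+a-w|^{-1/2}\big).
\]
Finally, $\cM_r(|\cdot-w|^{-1/2})\leq Cr^{-1/2}$ uniformly in $w$.
\end{proof}

\section{A Siegel lemma for big classes}

From now on $X$, $\alpha=\{\theta\}$ and $Y_1,\dots,Y_q$ are as in the
introduction, and $V=\vol(\alpha)$. We fix $0<\eta<1$ and write
$\theta'=\theta+\eta\omega$.

Put $K_0=\{V_\theta=0\}$, and let $\mathbf P=V^{-1}\one_{K_0}\theta^n$. This is
a probability measure. We first show that the test curve of a subspace produces
a random variable on $(K_0,\mathbf P)$ whose mean is almost $\beta$.

\begin{lemma}\label{lem:testcurve}
Let $Y\neq X$ be a nonempty closed subspace, and let $0<\gamma<\beta(\alpha,Y)$.
There are a finite set $\mathcal T\subset[0,\infty)$, $\theta$-psh functions
$\psi_\tau\leq0$ for $\tau\in\mathcal T$, and a Borel function
$h:K_0\to\mathcal T$ such that
\[
\psi_\tau\leq-\tau\lambda_Y+O(1),\qquad\psi_{h(x)}(x)=0,\qquad
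\int h\,\mathrm d\mathbf P>\gamma.
\]
\end{lemma}

\begin{proof}
Take $\pi$ and $E$ as in the definition of $\beta$. Let $s_E$ be the canonical
section of $\cO(E)$, with a smooth metric of curvature form $\vartheta$. The
function $v(\tau)=\vol(\pi^*\alpha-\tau\{E\})$ is nonincreasing and vanishes
for large $\tau$. Choose $\delta>0$ with
$\delta\sum_{l\geq1}v(l\delta)>\gamma V$, and let $\mathcal T$ be the set of
$\tau\in\delta\mathbb Z_{\geq0}$ with $v(\tau)>0$.

For $\tau\in\mathcal T$, the function
$\tau\log|s_E|+V_{\pi^*\theta-\tau\vartheta}$ is $\pi^*\theta$-psh. It is
therefore the pull-back of a $\theta$-psh function $u_\tau$, whose mass is
$v(\tau)$. Put $\psi_\tau=P[u_\tau]$, so that $\psi_0=V_\theta$.

The function $\psi_\tau$ is an $L^1$ limit of potentials more singular than
$u_\tau$, so $\pi^*\theta+\ddc\pi^*\psi_\tau\geq\tau[E]$. Thus
$\pi^*\psi_\tau-\tau\log|s_E|$ is quasi-psh, hence bounded above. This is the
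first assertion.

The set $K_\tau=\{\psi_\tau=0\}$ lies in $K_0$, and
$\mathbf P(K_\tau)=v(\tau)/V$ by \eqref{eq:model}. Define
$h(x)=\max\{\tau\in\mathcal T:x\in K_\tau\}$. Then
\[
\int h\,\mathrm d\mathbf P=\delta\sum_{l\geq1}\mathbf P(h\geq l\delta)
\geq\frac\delta V\sum_{l\geq1}v(l\delta)>\gamma.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:siegel}
For all large $m$ there is a $(\theta')^{\boxplus m}$-psh function $\Phi$ on
$X^m$, with analytic singularities, such that
$\Phi\leq-(1-\eta)m\Lambda_m+O(1)$.
\end{theorem}

\begin{proof}
Write $\Theta=\theta^{\boxplus m}$; its class is big. We first compute its
volume. If $u\leq0$ is $\Theta$-psh, then
$u(x_1,x')\leq V_\theta(x_1)+\max_{y\in X}u(y,x')$, and the last term is a
nonpositive $\theta^{\boxplus(m-1)}$-psh function of $x'$. By induction,
$V_\Theta(x)=\sum_iV_\theta(x_i)$, so $\{V_\Theta=0\}=K_0^m$. Since
$\Theta^{nm}=\frac{(nm)!}{(n!)^m}\prod_i\mathrm{pr}_i^*\theta^n$, we obtain
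from \eqref{eq:model} that
\begin{equation}\label{eq:prodmeasure}
\one_{K_0^m}\,\Theta^{nm}=\vol(\{\Theta\})\,\mathbf P^{\otimes m}.
\end{equation}

Fix $j$, put $\gamma_j=(1-\eta/2)\beta_j$, and apply Lemma
\ref{lem:testcurve} to $Y_j$ and $\gamma_j$. Define
\[
\Phi_j(x):=\max\Big\{\sum_{i=1}^m\psi_{\tau_i}(x_i)\ :\
\tau_i\in\mathcal T,\ \sum_i\tau_i\geq m\gamma_j\Big\}.
\]
The maximum is over a finite set, which is nonempty because
$\max\mathcal T>\gamma_j$. So $\Phi_j\leq0$ is $\Theta$-psh. As
$\lambda_j\geq0$, we have
\[
\Phi_j(x)\leq-m\gamma_j\min_i\lambda_j(x_i)+O(1).
\]
Moreover, $\Phi_j$ vanishes on $\{x\in K_0^m:\sum_ih(x_i)\geq m\gamma_j\}$. By
the weak law of large numbers, the $\mathbf P^{\otimes m}$-measure of this set
tends to $1$. In view of \eqref{eq:prodmeasure}, for large $m$ and all $j$,
\[
\int_{\{\Phi_j=0\}}\Theta^{nm}>\Big(1-\frac1q\Big)\vol(\{\Theta\}).
\]
Lemma \ref{lem:minorant} now gives a $\Theta$-psh function below all the
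$\Phi_j$. Let $\Phi$ be its $k$-th Demailly regularization.

Observe that $\min_i\lambda_j(x_i)$ is a Weil function of the subspace
$Y_j^m\subset X^m$. By Lemma \ref{lem:reg}, for large $k$ the function $\Phi$
is $(\theta')^{\boxplus m}$-psh and satisfies
\[
\Phi\leq-(1-\eta)m\beta_j\lambda_{Y_j^m}+O(1)\qquad\text{for every }j.
\]
If $(Y_j)_{j\in I}$ intersects properly, then so does $(Y_j^m)_{j\in I}$: the
regular sequences on the $m$ factors together form a regular sequence. Applying
Lemma \ref{lem:product} to each $I$ finishes the proof.
\end{proof}

\section{Auxiliary functions of curves}

We fix $m\geq2$ and $\Phi$ as in Theorem \ref{thm:siegel}, of type $(c,\fb)$.
For a map $f$, we write $f^m$ for the product of $m$ copies of $f$.

\begin{definition}
Let $\Sigma$ be a connected Riemann surface and $f:\Sigma\to X$ a holomorphic
map. An \emph{auxiliary function} of $f$ is an $(f^*\theta')^{\boxplus m}$-psh
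function $u$ on $\Sigma^m$, with analytic singularities, such that
\begin{equation}\label{eq:aux}
u\leq-(1-\eta)m\,\Lambda_m\circ f^m+C\quad\text{on }\Sigma^m
\end{equation}
for some constant $C$. Its \emph{order} is
$\kappa:=\min_{z\in\Sigma}\nu(u,(z,\dots,z))$.
\end{definition}

If $f$ is Zariski dense, then $\Phi\circ f^m$ is an auxiliary function. The
goal of this section is to produce auxiliary functions of bounded order for all
curves not contained in a fixed analytic subset.

\subsection{Bounding the order along the diagonal}

\begin{proposition}\label{prop:order}
Let $N$ be a compact complex manifold and $\fc$ a coherent ideal on $N^m$.
There is $M_0$ with the following property. If $\Sigma$ is a connected Riemann
surface and $f:\Sigma\to N$ satisfies $(f^m)^*\fc\neq0$, then
$\min_{z\in\Sigma}\ord_{(z,\dots,z)}(f^m)^*\fc\leq M_0$.
\end{proposition}

\begin{proof}
We adapt Ritt's method of characteristic sets \cite{Rit50}. Suppose that the
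statement fails. Then there are germs $f_\nu:(\CC,0)\to N$ such that
$(f_\nu^m)^*\fc$ is nonzero and has order at least $\nu$ all along the
diagonal. Passing to a subsequence, we may assume that all $f_\nu(0)$ lie in a
closed coordinate polydisc $K$, and that $\fc$ has finitely many generators
holomorphic near $K^m$. The ring $\cO(K)$ is Noetherian by Frisch's theorem
\cite{Fri67}.

Let $R=\cO(K)[x_i^{(k)}:1\leq i\leq\dim N,\ k\geq1]$. Each $P\in R$ can be
evaluated on $f_\nu$, by substituting its coordinates and their derivatives,
which gives a germ $P(f_\nu)$ at $0$. There is a derivation $D$ of $R$ with
$(DP)(f_\nu)=P(f_\nu)'$. Fix a nonprincipal ultrafilter on the indices $\nu$,
and put
\[
\fp=\{P\in R:\ P(f_\nu)=0\text{ for almost all }\nu\}.
\]
This is a prime ideal, stable under $D$.

\smallskip\noindent\textbf{Claim.} There are a finite set $A\subset\fp$ and
$H\notin\fp$ such that, for every $P\in\fp$, some $H^sP$ lies in the ideal
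generated by $A$ and its derivatives.

\smallskip
Order the variables $x_i^{(k)}$ first by $k$ and then by $i$. Call $i$
\emph{bound} if some $x_i^{(k_i)}$ is algebraic, in the fraction field of
$R/\fp$, over the subfield generated by $\cO(K)$ and the earlier variables.
Clearing denominators in its minimal polynomial gives $P_i\in\fp$ with
$H_i:=\partial P_i/\partial x_i^{(k_i)}\notin\fp$. For $l\geq1$,
\[
D^lP_i=H_i\,x_i^{(k_i+l)}+(\text{a polynomial in earlier variables}).
\]
Let $k_*$ be an upper bound for the $k_i$, and let $R_*$ be the Noetherian
subring involving only the variables with $k\leq k_*$. Let $A$ consist of the
$P_i$ and of finitely many generators of $\fp\cap R_*$, and put $H=\prod_iH_i$.

Given $P\in\fp$, we use the $D^lP_i$ to eliminate the variables $x_i^{(k)}$
with $i$ bound and $k>k_*$, starting from the last one. We find that some
$H^sP$ is congruent to a polynomial $Q\in\fp$ over $R_*$ in the $x_i^{(k)}$
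with $i$ not bound and $k>k_*$. These variables are algebraically independent
over $R_*/(\fp\cap R_*)$. So all coefficients of $Q$ lie in $\fp\cap R_*$,
which proves the claim.

\smallskip
For almost all $\nu$, the elements of $A$ vanish on $f_\nu$ while $H$ does not.
Fix such a $\nu$. By the claim, all of $\fp$ vanishes on $f_\nu$.

Let $g$ be one of the generators of $\fc$, and let $\gamma$ be a multi-index.
By the chain rule, there is $P_{g,\gamma}\in R$ such that
$\partial^\gamma(g\circ f^m)(z,\dots,z)=P_{g,\gamma}(f)(z)$ for every germ $f$
with $f(0)\in K$. We have $P_{g,\gamma}(f_{\nu'})=0$ whenever $\nu'>|\gamma|$,
so $P_{g,\gamma}\in\fp$. Hence every Taylor coefficient of $g\circ f_\nu^m$
vanishes. This contradicts $(f_\nu^m)^*\fc\neq0$.
\end{proof}

\subsection{The exceptional set}

\begin{theorem}\label{thm:aux}
There are an analytic subset $Z\subsetneq X$ and $\kappa_0\geq0$ such that
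every holomorphic map $f:\Sigma\to X$ from a connected Riemann surface, with
$f(\Sigma)\not\subset Z$, has an auxiliary function of order at most
$\kappa_0$.
\end{theorem}

\begin{proof}
Call a class of maps \emph{good} if the conclusion holds within that class, for
some $Z$ and $\kappa_0$. A finite union of good classes is good.

Let $B$ be a compact complex space and $\mathcal V\subset B\times X$ an
analytic subset, with fibres $\mathcal V_b\subset X$. Let
$\mathcal C_d(\mathcal V)$ be the class of maps $f$ for which there are
$b\in B$ and $z\in\Sigma$ with
\[
f(\Sigma)\subset\mathcal V_b\qquad\text{and}\qquad
\dim_{f(z)}\mathcal V_b\leq d.
\]
We prove that $\mathcal C_d(\mathcal V)$ is always good, by induction on $d$
and, for fixed $d$, on $\dim\mathcal V$. The theorem is the case where $B$ is a
point, $\mathcal V=X$ and $d=n$. For $d=-1$ the class is empty. We may assume
that $\mathcal V$ is irreducible. We may also assume that $\mathcal V\to X$ is
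surjective, since otherwise its image serves as $Z$.

\smallskip\noindent\textbf{Step 1: a smooth family.}
Take a resolution $\cY\to\mathcal V$, with induced surjection $e:\cY\to X$,
such that all $e^*Y_j$ are divisors supported in a simple normal crossing
divisor $\Delta$. Let $p:\cY\to B'$ be the Stein factorization of $\cY\to B$.

There is a dense Zariski open set $B^\circ$ of smooth points of $B'$ over which
$p$, and its restriction to each stratum of $\Delta$, is a submersion. For
$b\in B^\circ$, the fibre $N_b=p^{-1}(b)$ is a connected compact manifold, of a
fixed dimension $d'$. Near each of its points there are coordinates $(y,t)$ in
which $p=t$ and the components of $\Delta$ are given by coordinates $y_l=0$. In
particular,
\begin{equation}\label{eq:weilconst}
\lambda_j(e(y,t))=\lambda_j(e(y,0))+O(1).
\end{equation}

\noindent\textbf{Step 2: specializing $\Phi$.}
As $e$ is surjective, $\Phi':=\Phi\circ e^m$ has analytic singularities on
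$\cY^m$, of type $(c,\fb')$ with $\fb'=(e^m)^*\fb\neq0$. The union
$W^\circ=\bigcup_{b\in B^\circ}N_b^m$ is a connected manifold, and its closure
$W$ is an irreducible analytic subset of $\cY^m$. Put
$\mu=\min_{y\in W^\circ}\ord_y\fb'$. Let $\fc$ be the coherent ideal on $\cY^m$
generated by the derivatives of order at most $\mu$ of the sections of $\fb'$,
and let $S$ be its zero set. Then $S=\{y:\ord_y\fb'>\mu\}$.

Since $S\cap W\neq W$, the fibres of $S\cap W\to B'$ have dimension less than
$md'$ over a dense Zariski open set. Shrinking $B^\circ$, we may assume that
$N_b^m\not\subset S$ for all $b\in B^\circ$. Equivalently, the minimal order of
$\fb'$ on $N_b^m$ is $\mu$.

Fix $b\in B^\circ$. Coordinates on $B^\circ$ centred at $b$, taken on each
factor, define a submersion $\tau$ near $N_b^m\subset\cY^m$ with zero fibre
$N_b^m$. Lemma \ref{lem:lead} gives a function $\Psi_b:=\Phi'_{N_b^m}$ on
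$N_b^m$. It is $(e^*\theta')^{\boxplus m}$-psh, with analytic singularities of
type $(c,\fc|_{N_b^m})$.

We claim that
\begin{equation}\label{eq:Psibound}
\Psi_b\leq G+C_b\quad\text{on }N_b^m,\qquad\text{where }
G:=-(1-\eta)m\,\Lambda_m\circ e^m|_{N_b^m}.
\end{equation}
Indeed, use the product coordinates $(y,\tau)$ coming from Step 1. By Theorem
\ref{thm:siegel} and \eqref{eq:weilconst}, the local generators of $\fb'$
satisfy $|g(y,\tau)|\leq Ce^{G(y)/c}$. By Cauchy's estimates, the same bound
holds for their derivatives of order $\mu$ in $\tau$, at $\tau=0$. This gives
\eqref{eq:Psibound} locally, hence globally by compactness.

\smallskip\noindent\textbf{Step 3: three cases.}
Choose an analytic subset $\mathcal V_1\subsetneq\mathcal V$ that contains the
image of $\cY\setminus p^{-1}(B^\circ)$, and outside which $\cY\to\mathcal V$
is an isomorphism. Let $f\in\mathcal C_d(\mathcal V)$, with parameter
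$b_0\in B$.

If $\{b_0\}\times f(\Sigma)\subset\mathcal V_1$, then
$f\in\mathcal C_d(\mathcal V_1)$. This class is good, by induction on the
dimension.

Otherwise $f$ lifts to a map $\tilde f:\Sigma\to N_b$ for some $b\in B^\circ$,
with $e\circ\tilde f=f$. At a general point $z$ we have
$d'=\dim_{f(z)}\mathcal V_{b_0}$, so $d'\leq d$ by upper semicontinuity of the
local dimension.

If $\tilde f(\Sigma)^m\not\subset S$, then $\Psi_b\circ\tilde f^m$ is an
auxiliary function of $f$, by \eqref{eq:Psibound}. Its singularities have type
$(c,(\tilde f^m)^*\fc)$. By Proposition \ref{prop:order}, applied to $\cY$ and
$\fc$, its order is at most $cM_0$. So these maps form a good class.

Finally, suppose that $\tilde f(\Sigma)^m\subset S$. Let $i$ be the least
integer with $\tilde f(\Sigma)^i\times N_b^{m-i}\subset S$. Then $i\geq1$, and
there are $y'\in\tilde f(\Sigma)^{i-1}$ and $y''\in N_b^{m-i}$ such that the
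slice
\[
\{y\in N_b:(y',y,y'')\in S\}
\]
is a proper analytic subset of $N_b$. This slice contains $\tilde f(\Sigma)$.
Put $B_i=B'\times\cY^{i-1}\times\cY^{m-i}$ and
\[
\mathcal V^{(i)}=\big\{\big((b,y',y''),e(y)\big)\ :\
p(y)=b,\ (y',y,y'')\in S\big\}\subset B_i\times X.
\]
This set is analytic by Remmert's theorem, and it does not depend on $f$. Its
fibre over the parameter just found contains $f(\Sigma)$ and has dimension at
most $d'-1\leq d-1$. Thus $f$ lies in one of the $m$ classes
$\mathcal C_{d-1}(\mathcal V^{(i)})$, which are good by induction on $d$.
\end{proof}

\section{Applications to value distribution}

We keep the notation of the previous section. If $u$ is an auxiliary function
of $f$, then \eqref{eq:aux} gives
\begin{equation}\label{eq:lelong}
\nu(u,(z,\dots,z))\geq(1-\eta)m\,k_f(z)\qquad\text{for all }z\in\Sigma.
\end{equation}
Indeed, in a local coordinate,
$\min_i\lambda_j(f(z_i))\geq-\ord_z(f^*Y_j)\log\max_i|z_i-z|-O(1)$.

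\subsection{Entire curves}

\begin{proposition}\label{prop:entire}
Let $f:\CC\to X$ be nonconstant, with an auxiliary function of order $\kappa$.
Put $M_1=\kappa/((1-\eta)m)$. Then, outside a set of finite Lebesgue measure,
\[
(1-\eta)\Big(\cM_r(\Lambda\circ f)+N\big(r,(k_f-M_1)^+\big)\Big)
\leq T_{\theta'}(r)+o(T_\omega(r)).
\]
\end{proposition}

\begin{proof}
In this proof constants may depend on $f$ and on the auxiliary function $u$,
but not on the radii. Put $\ell_j=\lambda_j\circ f$.

\smallskip\noindent\textbf{Step 1: the leading term.}
Pick $z_0$ with $\nu(u,(z_0,\dots,z_0))=\kappa$. For a general $a\in\CC^m$ with
$|a_i|\leq1$, the function
\[
U(z,t):=u(z+ta_1,\dots,z+ta_m)
\]
has Lelong number $\kappa$ at $(z_0,0)$. Restriction does not decrease Lelong
numbers, so $\kappa$ is the minimal Lelong number of $U$ on $F=\{t=0\}$. Let
$w=U_F$, as in Lemma \ref{lem:lead}. Then $mf^*\theta'+\ddc w$ is a positive
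measure. By that lemma and \eqref{eq:lelong}, it has mass at least
$((1-\eta)mk_f(z)-\kappa)^+$ at each point $z$. So \eqref{eq:jensen} gives
\begin{equation}\label{eq:lower}
(1-\eta)m\,N\big(r,(k_f-M_1)^+\big)\leq mT_{\theta'}(r)+\cM_r(w)+C.
\end{equation}

To bound $w$ from above, choose a smooth function $\phi$ on $\CC$ with
$\ddc\phi=f^*\theta'$. The function $U+\sum_i\phi(z+ta_i)-\kappa\log|t|$ is psh
off $F$ and locally bounded above near $F$. Its psh extension equals $w+m\phi$
on $F$. Denote by $\mathbf E$ the mean over the circle $|t|=sr$, where $s>0$
will be chosen below. The sub-mean inequality in $t$ gives
\[
w(z)\leq\mathbf E\,U(z,t)-\kappa\log(sr)
+\sum_i\mathbf E\big(\phi(z+ta_i)-\phi(z)\big).
\]
Now use \eqref{eq:aux}, together with the inequality
$\min_i\ell_j(z+ta_i)\geq\ell_j(z)-\sum_i|\ell_j(z+ta_i)-\ell_j(z)|$. For
$r\geq1$ and almost every $z$ with $|z|=r$, we obtain
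\begin{equation}\label{eq:upper}
\begin{split}
w(z)\leq{}&-(1-\eta)m\Lambda(f(z))+\kappa\log\frac1s+C\\
&+C\sum_{i,j}\mathbf E\,|\ell_j(z+ta_i)-\ell_j(z)|
+\sum_i\mathbf E\big(\phi(z+ta_i)-\phi(z)\big).
\end{split}
\end{equation}

\noindent\textbf{Step 2: the error terms.}
Put $T=T_\omega+3$. Let $0<\delta\leq1$, $R=r(1+\delta)$ and
$\rho=r(1+\delta/2)$, so that $\log(R/\rho)\geq\delta/4$. Then
\[
\int_{|z|<\rho}f^*\omega\leq4T(R)/\delta.
\]
Since $-\lambda_j$ is quasi-psh, $\sigma_j:=Cf^*\omega-\ddc\ell_j$ is a
positive measure for large $C$. By \eqref{eq:jensen},
$\cM_{r'}(\ell_j)+N(r',\sigma_j)\leq CT(r')$ for all $r'\geq1$, and both terms
on the left are nonnegative. Consequently
\[
\cM_\rho(\ell_j)+|\ddc\ell_j|(\{|z|<\rho\})\leq CT(R)/\delta.
\]
By the Riesz representation, Lemma \ref{lem:shift} applies to $\ell_j$, with
$A\leq CT(R)/\delta$.

We take $s=\delta^6/(4T(R)^2)$. Then $sr\leq\rho-r$, so the last sum in
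\eqref{eq:upper} does not change when we subtract from $\phi$ a harmonic
function on $\{|z|<\rho\}$. We may therefore replace $\phi$ by the Green
potential of $f^*\theta'$ on that disc, to which Lemma \ref{lem:shift} applies
with the same bound for $A$.

With this choice of $s$, the mean over $|z|=r$ of the second line of
\eqref{eq:upper} is at most $C$. Combining with \eqref{eq:lower}, we get
\begin{equation}\label{eq:tworadii}
(1-\eta)\Big(\cM_r(\Lambda\circ f)+N\big(r,(k_f-M_1)^+\big)\Big)
\leq T_{\theta'}(r)+C\log\frac{T(r(1+\delta))}\delta.
\end{equation}

\noindent\textbf{Step 3: the choice of $\delta$.}
Since $T_\omega$ is convex in $\log r$ and $f$ is nonconstant,
$T_\omega(r)/\log r$ increases to a limit in $(0,\infty]$. If the limit is
finite, take $\delta=1$. The last term of \eqref{eq:tworadii} is then
$O(\log\log r)=o(T_\omega(r))$.

If the limit is infinite, take $\delta=1/(rT(r))$. By Borel's lemma,
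$T(r+1/T(r))\leq2T(r)$ outside a set of finite measure. Outside that set, the
last term is $O(\log T(r)+\log r)=o(T_\omega(r))$.
\end{proof}

\subsection{Compact curves and the main theorem}

\begin{proposition}\label{prop:compact}
Let $\Sigma$ be compact of genus $g$, and let $f:\Sigma\to X$ have an auxiliary
function of order $\kappa$. Then
\[
\sum_{z\in\Sigma}\big((1-\eta)mk_f(z)-\kappa\big)^+
\leq m\int_\Sigma f^*\theta'+\kappa(2g-2).
\]
\end{proposition}

\begin{proof}
Let $z$ be a coordinate on a disc in $\Sigma$. Apply Lemma \ref{lem:lead} to
the auxiliary function, with $\tau=(z_2-z_1,\dots,z_m-z_1)$, and call the
leading term $w_z$. The minimal Lelong number on the diagonal of the disc is
$\kappa$, since $\kappa$ is the generic value on the diagonal of $\Sigma^m$.

For another coordinate $z'$, the ratio $|\tau'|/|\tau|$ tends to
$|\mathrm dz'/\mathrm dz|$ at the diagonal. Hence
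$w_{z'}=w_z-\kappa\log|\mathrm dz'/\mathrm dz|$. So if
$\xi=\xi_z\,\mathrm dz$ is a nonzero meromorphic form, then
$w_z-\kappa\log|\xi_z|$ is a globally defined function.

It follows that $mf^*\theta'+\ddc w_z$ is a global positive measure, of mass
$m\int_\Sigma f^*\theta'+\kappa(2g-2)$. By Lemma \ref{lem:lead} and
\eqref{eq:lelong}, its mass at each point $z$ is at least
$((1-\eta)mk_f(z)-\kappa)^+$.
\end{proof}

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there are $Z\subsetneq X$ and $M$ such that
\eqref{eq:smt} and \eqref{eq:abc} hold for all the curves described in Theorem
\ref{ithm:main}.
\end{theorem}

\begin{proof}
Since $\alpha$ is big, there are $C_1>0$ and a function $\varphi\leq0$ with
analytic singularities such that $\theta+\ddc\varphi\geq\omega/C_1$. Suppose
that the image of $f$ is not contained in $\{\varphi=-\infty\}$. Then
$T_\omega\leq C_1T_\theta+O(1)$ for an entire curve, by \eqref{eq:jensen}, and
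$\int_\Sigma f^*\omega\leq C_1\int_\Sigma f^*\theta$ for a compact curve.

Choose $\eta$ with $(1+C_1\eta)/(1-\eta)<1+\varepsilon$. Take $m$ from Theorem
\ref{thm:siegel}, and $Z$ and $\kappa_0$ from Theorem \ref{thm:aux}. Enlarge
$Z$ by $\{\varphi=-\infty\}$ and $\bigcup_jY_j$, and put
$M=\kappa_0/((1-\eta)m)$. Now \eqref{eq:smt} follows from Proposition
\ref{prop:entire}, and \eqref{eq:abc} from Proposition \ref{prop:compact}.
\end{proof}

\subsection{Defect relations}

\begin{corollary}\label{cor:defect}
Let $f:\CC\to X$ be Zariski dense.

\noindent (i) If $Y_1,\dots,Y_q$ intersect properly, then
$\sum_j\beta_j\delta_f(Y_j)\leq1$.

\noindent (ii) If $X$ has a connected finite \'etale cover of degree $d\geq1$,
then
\[
\sum_{p\in X}\delta_f(p)\leq\frac{n+1}n\,\big(d\vol(\alpha)\big)^{-1/n}.
\]
\end{corollary}

\begin{proof}
In (i) we have $\Lambda=\sum_j\beta_j\lambda_j$, so the assertion follows from
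\eqref{eq:smt} by letting $\varepsilon\to0$.

For (ii) we pass to the cover, as in \cite{MR15}. The curve lifts to a Zariski
dense curve with the same characteristic function, and the volume is multiplied
by $d$. The Weil function of $p$ pulls back to the sum of the Weil functions of
its preimages, up to $O(1)$. Apply \eqref{eq:smt} and Lemma \ref{lem:point} to
the preimages of any finite set of points.
\end{proof}

\begin{example}\label{ex:sharp}
Let $n\geq3$, and let $A=\CC^{n-1}/\Gamma$ be a torus whose proper analytic
subsets are all finite. Let $\chi:\Gamma\to S^1$ be a character of infinite
order, and put
\[
X=(\CC^{n-1}\times\PP^1)/\Gamma,\qquad
\gamma\cdot(v,w)=(v+\gamma,\chi(\gamma)w).
\]
The Fubini--Study form $\omega_1$ of area one descends to $X$, as does a flat
K\"ahler form $\omega_A$. Take $\theta=\omega_1+\omega_A$. The disjoint
divisors $D_0=\{w=0\}$ and $D_\infty=\{w=\infty\}$ both have class
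$\{\omega_1\}$. Since
$\vol(\alpha-\tau\{\omega_1\})=(1-\tau)^+\vol(\alpha)$, we get
$\beta(\alpha,D_0)=\beta(\alpha,D_\infty)=1/2$.

An effective divisor on $X$ is cut out by a binary form whose coefficients are
sections of line bundles on $A$. These bundles differ from one another by
powers of the flat bundle of $\chi$. As $A$ has no divisors, a nonzero
coefficient vanishes nowhere. As $\chi$ has infinite order, only one
coefficient is nonzero. Thus $D_0$ and $D_\infty$ are the only prime divisors,
and every meromorphic function on $X$ is constant.

For $v\neq0$, let $f(z)$ be the class of $(zv,e^{z^3})$. The Zariski closure of
$f(\CC)$ maps onto $A$ and is neither $D_0$ nor $D_\infty$, so it is $X$. We
have $T_{\omega_A}(r)=O(r^2)$, while $T_{\omega_1}(r)\sim r^3/\pi$. Since $f$
omits both divisors, \eqref{eq:jensen} gives
$\delta_f(D_0)=\delta_f(D_\infty)=1$. So equality holds in Corollary
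\ref{cor:defect}(i).
\end{example}

\end{document}
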